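\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Rem}[Def]{Remark}

\newcommand\bbR{\mathbb{R}}
\newcommand\bbC{\mathbb{C}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\id{\mathrm{id}}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Tr}{Tr}

\title{Classification of Injective $W^\ast$-Module Categories for $SO(3)_{2m}$}
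\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the indecomposable $\ast$-module categories for $SO(3)_{2m}$ without assuming semisimplicity: the endomorphism algebras may be any injective von Neumann algebras with separable predual. For $m\geq 2$ there are exactly three over each injective factor not of type I, except that there are $7$, $7$ and $15$ for $m=2,4,7$. There are two semisimple ones, except for $m=4,7$ where there are six. For $m=7$ this corrects the count of Evans and Pugh. The list comes from a classification of the indecomposable actions of an arbitrary unitary fusion category on injective von Neumann algebras, which needs no freeness hypothesis and includes type $\mathrm{III}_0$. We also classify the finite depth subfactors of infinite injective factors.
\end{abstract}

{\footnotesize
\tableofcontents
}

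\section{Introduction}

The two chiral halves of a rational conformal field theory are joined by a module category over a modular tensor category. In operator algebraic terms, a semisimple $\ast$-module category is an action by bimodules on a finite dimensional $C^\ast$-algebra. The actions met in conformal nets and in subfactor theory are instead on injective factors of type II or III. All of these are $W^\ast$-module categories, and it is natural to ask for one classification which contains them all.

We answer this question for the modular tensor category $\cC^m$ of $SO(3)$ at level $2m$. Its semisimple $\ast$-module categories were studied by Evans and Pugh \cite[\S5.4]{EP} by means of nimreps and cell systems. They list six for $m=4$, four for $m=7$ and two otherwise, and conjecture that the $\ast$-structure is no restriction. That every semisimple module category has a unique $\ast$-structure is now known for all unitary fusion categories \cite{CGGH,Re}. Semisimple module categories can also be found from Lagrangian algebras \cite{DMNO,DNO}, a method which has been carried as far as $SU(7)$ \cite{EMG}.

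We remove the semisimplicity assumption. For $m\geq2$, Theorem \ref{thm:main} gives the following numbers of indecomposable $W^\ast$-module categories.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & $m=2$ & $m=4$ & $m=7$ & other $m$ \\
\hline\hline
type I (semisimple) & 2 & 6 & 6 & 2 \\
\hline
over each injective factor not of type I & 7 & 7 & 15 & 3 \\
\hline
\end{tabular}
\end{center}
The first row differs from \cite{EP} at $m=7$, where each of the two exceptional graphs carries two module categories (Remark \ref{rem:14}).

The second row is a case of Theorem \ref{thm:general}, which holds for every unitary fusion category $\cC$. The indecomposable injective $W^\ast$-module categories over $\cC$ which are not of type I correspond bijectively to triples $(A,\Gamma,Y)$. Here $A$ is a connected \'etale algebra in the Drinfeld centre, $\Gamma$ is a subgroup of $\Aut(A)$, and $Y$ is an ergodic flow on which $\Gamma$ acts faithfully. For trivial $\cC$ this is the classification of injective factors by the flow of weights \cite{Co,Kr,Ha}.

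Actions of finite groups on injective factors were classified in \cite{Jo,ST1,KST}, and a large class of actions of discrete Kac algebras in \cite{MT3}. For tensor categories the basic result is Popa's uniqueness theorem in type II \cite{Po1}, extended to multifusion categories in \cite{BCEGP}. The type II case of Theorem \ref{thm:general} follows from it and the reduction in Section \ref{sect:module}. For type III there are results of Popa \cite{Po2}, Loi \cite{Loi} and Winsl\o w \cite{Wi} on subfactors, and Tomatsu's uniqueness theorem for centrally free actions \cite{To}. We know of no earlier classification for fusion categories which allows arbitrary actions in all types.

Our analytic input is Tomatsu's theorem and the work of Masuda and Tomatsu \cite{MT1}. They do not apply directly. An action need not be fully faithful, and it may contain modular endomorphisms, which are centrally trivial, or endomorphisms with no Connes--Takesaki module. We show that every action is induced from one with none of these defects, and that what is left is recorded by a canonical Tannakian subcategory of a Drinfeld centre. The construction in Proposition \ref{prop:reduced} is based on Izumi's discovery that modular endomorphisms form group duals, whose crossed products enlarge the flow of weights \cite{Iz}. It is also close in spirit to the decomposition of type III inclusions in \cite{Ko}.

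Section \ref{sect:etale} lists the \'etale algebras in the centre of $\cC^m$. Section \ref{sect:module} reduces $W^\ast$-module categories to outer actions of multifusion categories, and Section \ref{sect:flows} constructs the invariant. Injectivity is first needed in Section \ref{sect:classification}, which ends with the main theorem. Section \ref{sect:subfactors} contains the application to subfactors.

\section{\'Etale algebras for $SO(3)_{2m}$} \label{sect:etale}

\subsection{\'Etale algebras and multifusion categories}

All categories are over $\bbC$, and semisimple categories have finitely many simple objects. By an \emph{\'etale algebra} in a braided fusion category $\cB$ we always mean a commutative separable algebra $B$ which is connected, i.e.\ $\dim\Hom(1,B)=1$. Its category of local modules is $\cB^0_B$. An \'etale algebra in a Drinfeld centre $\cZ(\cC)$ is \emph{Lagrangian} if its category of local modules is trivial. We use the following facts.

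\begin{itemize}
\item[(E1)] \'Etale algebras in $\cB^0_B$ are \'etale algebras $A$ in $\cB$ together with an algebra embedding $B\to A$, and they have the same local modules. Indecomposable semisimple module categories over a fusion category $\cC$ correspond bijectively to Lagrangian algebras $L$ in $\cZ(\cC)$. The forgetful functor from $\cZ(\cC)$ to the dual fusion category is then the free $L$-module functor \cite[\S\S3--4]{DMNO}.

\item[(E2)] In a unitary fusion category every connected separable algebra is isomorphic to a Q-system, so every semisimple module category is unitarisable \cite{CGGH}. Every equivalence of unitary fusion categories, or of unitary semisimple module categories, is isomorphic to a unitary one \cite{Re}.

\item[(E3)] Let $\cB$ be unitary, $A$ \'etale, and $\Gamma$ a subgroup of the finite group $\Aut(A)$. Then $B=A^\Gamma$ is \'etale, and $E(V)=(A\otimes V)^\Gamma$ is a fully faithful braided functor $\Rep(\Gamma)\to\cB^0_B$. Conversely, an \'etale algebra $B$ and such a functor $E$ give the \'etale algebra $A=E(\Fun(\Gamma))$ with a faithful action of $\Gamma$. These constructions are mutually inverse \cite{Ki,Mu}.
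\end{itemize}

A \emph{multifusion category} $\cF$ will always be unitary and indecomposable. Thus $1=\bigoplus_i1_i$ with $1_i$ simple, and each $\cF_{ji}=1_j\otimes\cF\otimes1_i$ is non-zero. A \emph{corner} is obtained by keeping a non-empty subset of the indices. Restriction to a corner is an equivalence of Drinfeld centres \cite{KZ}. We can recover $\cF$ as the category of $\cF_{ii}$-module endofunctors of $\bigoplus_j\cF_{ji}$. Hence by (E2) equivalences of multifusion categories can also be made unitary.

We call $\cF$ \emph{complete} if every indecomposable semisimple right $\cF_{ii}$-module category is equivalent to some $\cF_{ji}$. This does not depend on $i$. By adjoining the finitely many missing module categories \cite{ENO}, we see that every $\cF$ is a corner of a complete one. If $\cF$ is complete, every connected separable algebra in $\cF_{ii}$ is isomorphic to $\bar\kappa\otimes\kappa$ for some $j$ and some simple $\kappa\in\cF_{ji}$.

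A functor is \emph{dominant} if every object of its target is a summand of an object in its image. The next statement is essentially known.

\begin{Prop} \label{prop:dominant}
Let $\cC$ be a unitary fusion category. For an \'etale algebra $B$ in $\cZ(\cC)$, the category $\cC_B$ of $B$-modules in $\cC$ is multifusion, the free module functor $\cC\to\cC_B$ is dominant, and $\cZ(\cC_B)\simeq\cZ(\cC)^0_B$. Every dominant unitary tensor functor from $\cC$ to a multifusion category is unitarily equivalent to one of these. The equivalences $\cC_B\to\cC_{B'}$ compatible with the functors from $\cC$ are those induced by algebra isomorphisms $B\to B'$.
\end{Prop}

\begin{proof}
For the first assertion see \cite[Theorem 3.20]{DMNO}; the unitary structure comes from (E2). Let $\cC\to\cF$ be dominant. Its right adjoint $I$ is exact and faithful. So $B=I(1)$ is a commutative algebra in $\cZ(\cC)$, and $I$ induces a tensor equivalence $\cF\simeq\cC_B$ compatible with the functors from $\cC$. This is \cite[Proposition 6.1]{BN}; a version in which the unit need not be simple is in \cite[\S6]{BLV}. The construction of $B$ is natural for equivalences, which gives the last assertion.

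The $B$-modules in $\cZ(\cC)$ form the category of $\cC$-bimodule functors from $\cC$ to $\cF$. This is semisimple \cite{ENO}, so $B$ is separable. It is connected, since a non-trivial idempotent of $\Hom_{\cZ(\cC)}(1,B)$ would decompose $\cF$. Finally, the equivalences can be made unitary, and a monoidal isomorphism between unitary tensor functors can be replaced by the unitary part of its polar decomposition.
\end{proof}

\subsection{The $SO(3)_{2m}$ category $\cC^m$}

Let $\lambda^{(0)},\ldots,\lambda^{(4m)}$ be the simple objects of $SU(2)_{4m}$. Then $\cC^m$ is the category of local modules over $D=\lambda^{(0)}\oplus\lambda^{(4m)}$. As in \cite{EP}, its simple objects are denoted by $\rho_0,\ldots,\rho_{m-1}$ and $Q_\pm$. The non-trivial automorphism of $D$ induces the braided autoequivalence $\iota$ which interchanges $Q_+$ and $Q_-$.

The category $\cC^1$ is pointed with group $\bbZ_3$. The category $\cC^2$ is the product of two Fibonacci categories, which are interchanged by $\iota$. The group of braided autoequivalences of $\cC^m$ is $\{\id,\iota\}$, except for $m=4$ where it is $S_3$, and that of a Fibonacci category is trivial \cite{EM1,EM2}.

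\begin{Lemma} \label{lem:simple}
For $m\neq2$, $\cC^m$ has no non-trivial proper fusion subcategory. For $m=2$ the only ones are the two Fibonacci factors.
\end{Lemma}

\begin{proof}
The cases $m=1,2$ are clear, so let $m\geq3$. The object $\rho_1$ generates $\cC^m$, and $\rho_1\prec\rho_j\otimes\rho_j$ for $1\leq j\leq m-1$. We have
$$\rho_1^2=\rho_0+\rho_1+\rho_2,\quad \rho_1Q_\pm=\rho_{m-1}+Q_\mp,\quad \rho_1\rho_{m-1}=\rho_{m-2}+\rho_{m-1}+Q_++Q_-.$$
These give $\rho_2Q_\pm=\rho_{m-2}+\rho_{m-1}+Q_\pm$, so $\rho_2\prec Q_\pm\otimes\overline{Q_\pm}$. Thus every non-trivial simple object generates $\cC^m$.
\end{proof}

\begin{Lemma} \label{lem:twins}
For $m\neq7$ the only \'etale algebra in $\cC^m$ is $\rho_0$. In $\cC^7$ there are exactly two others, $F_+$ and $F_-$, which are interchanged by $\iota$. Both have underlying object $\rho_0\oplus\rho_5$, trivial automorphism group, and the Fibonacci category $(G_2)_1$ as category of local modules.
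\end{Lemma}

\begin{proof}
By \cite[\S6]{KO}, an \'etale algebra in $SU(2)_{4m}$ is isomorphic to $\lambda^{(0)}$ or $D$, or else $m=7$ and it is isomorphic to the algebra
$$G=\lambda^{(0)}\oplus\lambda^{(10)}\oplus\lambda^{(18)}\oplus\lambda^{(28)}$$
of the conformal embedding $SU(2)_{28}\subset(G_2)_1$. There are two embeddings $D\to G$, differing by the automorphism of $D$. By (E1) they give algebras $F_\pm$, and it is enough to show that $\Aut(G)$ is trivial.

If not, take a subgroup $\Gamma$ of prime order. By (E3), $G^\Gamma$ is a proper \'etale subalgebra, and $G$ is a sum of invertible $G^\Gamma$-modules. Since $G^\Gamma$ is $\lambda^{(0)}$ or $D$, every simple summand of $G$ then has dimension at most $2$. But $\lambda^{(10)}$ has dimension $\sin(11\pi/30)/\sin(\pi/30)>2$.
\end{proof}

\subsection{Classification of \'etale algebras in the centre}

Put $\ell(4)=\ell(7)=6$ and $\ell(m)=2$ otherwise. Put $e(2)=e(4)=7$, $e(7)=15$ and $e(m)=3$ otherwise.

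\begin{Prop} \label{prop:count}
There are $e(m)$ isomorphism classes of \'etale algebras in $\cZ(\cC^m)$, of which $\ell(m)$ are Lagrangian. Their automorphism groups are trivial, except that the two Lagrangian algebras for $m=1$ have automorphism group $\bbZ_3$.
\end{Prop}

\begin{proof}
We have $\cZ(\cC^m)=\cC^m\boxtimes(\cC^m)^{\mathrm{rev}}$. By \cite[Theorem 3.6]{DNO}, an \'etale algebra $A$ in this product is given by its intersections $A_1$, $A_2$ with the two factors, fusion subcategories $\cD_i\subset(\cC^m)^0_{A_i}$, and a braided equivalence $\psi:\cD_1\to\cD_2$. As an algebra over $A_1\boxtimes A_2$ it is the canonical algebra $\bigoplus_X\overline X\boxtimes\psi(X)$, where $X$ runs over the simple objects of $\cD_1$. The data are unique up to isomorphisms of $A_1$, $A_2$ and of $\psi$. The algebra is Lagrangian exactly when $\cD_i=(\cC^m)^0_{A_i}$ for both $i$. By Lemma \ref{lem:twins} the $A_i$ have no automorphisms, so we only have to count the data.

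For $m\neq2,7$ we obtain the trivial algebra, and one Lagrangian algebra for each braided autoequivalence. For $m=2$ there are in addition four ways to match one Fibonacci factor on each side. For $m=7$ there are nine algebras $A_1\boxtimes A_2$, two Lagrangian algebras with $A_1=A_2=\rho_0$, and four Lagrangian algebras with $A_1,A_2\in\{F_+,F_-\}$.

An automorphism of $A$ is trivial on $A_1$ and $A_2$, so it acts by a scalar $c_X$ on each $\overline X\boxtimes\psi(X)$. It is multiplicative exactly when $c_{X''}=c_Xc_{X'}$ whenever $X''\prec X\otimes X'$. Unless $\cD_1=\cC^1$, the category $\cD_1$ is generated by a simple $X$ with $X\prec X\otimes X$, and so all the scalars are $1$. For $\cD_1=\cC^1$ they form a character of $\bbZ_3$.
\end{proof}

\section{$W^\ast$-module categories} \label{sect:module}

Apart from ultrapowers, all von Neumann algebras have separable predual. We write $\Mod(M)$ for the $W^\ast$-category of separable Hilbert spaces with a normal right action of $M$. It determines $M$ up to Morita equivalence. The normal $\ast$-endofunctors of $\cM=\Mod(M)$ form a tensor category $\End(\cM)$, equivalent to that of $M$-$M$ bimodules. The endomorphism algebra of its unit is the centre $Z(M)$.

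\begin{Def}
A {\bf $W^\ast$-module category} over a multifusion category $\cF$ is a non-zero category $\cM=\Mod(M)$ with a unitary tensor functor $\cF\to\End(\cM)$. It is {\bf indecomposable} if it is not a direct sum of two $W^\ast$-module categories. It is {\bf injective}, or of {\bf type I}, if $M$ is. It is an {\bf outer action} if the functor is fully faithful. Equivalence means unitary equivalence of module categories.
\end{Def}

For a factor $N$ we write $\cM\boxtimes\Mod(N)$ for $\Mod(M\,\overline\otimes\,N)$, with $\cF$ acting on the first tensor factor. From now on $\cC$ is any unitary fusion category.

\begin{Lemma} \label{lem:centre}
If $\Mod(M)$ is an indecomposable $W^\ast$-module category over $\cC$, then $Z(M)$ is finite dimensional.
\end{Lemma}

\begin{proof}
Let $X$ be the sum of the simple objects of $\cC$, and put $c=d(X)^2$. For an object $x$, the normalised partial trace $t_x:\End(X\otimes x)\to\End(x)$ is unital and positive. It satisfies $a\leq c\,(1_X\otimes t_x(a))$ for $a\geq0$ \cite[\S2]{LR}. For $z\in Z(M)$ the maps $t_x(z_{X\otimes x})$ are natural in $x$, and so define an element $T(z)\in Z(M)$.

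Let $z$ be a projection for which $T(z)\geq c^{-1}$ fails. Then $\|T(z)_x\|<c^{-1}$ for some $x\neq0$. The projection $z_{X\otimes x}$ has norm less than $1$, so it is zero. The objects $x$ with $z_{X\otimes x}=0$ form a module subcategory closed under sums and subobjects. By duality its orthogonal complement is also a module subcategory, and must therefore vanish. As $1\prec X$, we get $z=0$.

Thus $T(z)\geq c^{-1}$ for every non-zero central projection. Since $T(1)=1$, at most $c$ of these can be mutually orthogonal.
\end{proof}

\begin{Prop} \label{prop:outer}
Equivalence classes of indecomposable $W^\ast$-module categories over $\cC$ correspond bijectively to pairs consisting of an \'etale algebra $B$ in $\cZ(\cC)$ and an equivalence class of outer actions of $\cC_B$, taken up to isomorphisms of $B$.
\end{Prop}

\begin{proof}
The functors $X\otimes-$ have conjugates, so by Lemma \ref{lem:centre} their endomorphism algebras are finite dimensional \cite{LR}. Their summands form a full subcategory $\cF\subset\End(\cM)$ which is semisimple, has finitely many simple objects, and is closed under products and conjugates. It is indecomposable because $\cM$ is. So the action is the composite of a dominant functor $\cC\to\cF$ and an outer action of $\cF$. Conversely, any such composite is indecomposable, and has $\cF$ as its category of summands. An equivalence of $\cC$-module categories carries one factorisation to the other. Now apply Proposition \ref{prop:dominant}.
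\end{proof}

For an outer action of $\cF$ we have $M=\bigoplus_iN_i$, where the $N_i$ are factors which we take to be infinite. A non-zero object of $\cF_{ji}$ then acts as a unital normal homomorphism $N_i\to N_j$ of finite index, which we denote by the same letter. The tensor product becomes composition, and the morphism spaces are the intertwiner spaces
$$(\kappa,\kappa')=\{a : a\kappa(x)=\kappa'(x)a\ \text{ for all }x\}.$$
For a fusion category, equivalence of outer actions is cocycle conjugacy. Since the indices are finite, if one $N_i$ is injective, or of type I, then so are all.

We need the following form of the correspondence between Q-systems and finite index extensions \cite{Lo,CHJP}.

\begin{Lemma} \label{lem:corner}
Restriction is a bijection from equivalence classes of outer actions of $\cF$ to equivalence classes of outer actions of any corner.
\end{Lemma}

\begin{proof}
It is enough to consider a corner $\cF_{ii}$. Choose a simple $\kappa_j\in\cF_{ji}$ for each $j$. Then $\cF$ is the category of bimodules over the Q-systems $\bar\kappa_j\kappa_j$ in $\cF_{ii}$. In any $W^\ast$-module category over $\cF$, the functor $\bar\kappa_j\otimes-$ identifies the $j$th component with the $\bar\kappa_j\kappa_j$-modules in the $i$th component. Conversely, these categories of modules extend any action of $\cF_{ii}$ to $\cF$. By Frobenius reciprocity, the morphisms between objects of the form $\kappa_kX\bar\kappa_j$ are computed in $\cF_{ii}$. So the extension of an outer action is outer.
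\end{proof}

\section{Flows of weights} \label{sect:flows}

\subsection{Canonical extensions}

Let $N$ be an infinite factor. Its core $\wt N$ is generated by $N$ and the unitaries $\varphi^{it}$, for faithful normal semifinite weights $\varphi$. The dual action $\theta$ of $\bbR$ has fixed point algebra $N$. By an \emph{ergodic flow} we mean an abelian von Neumann algebra with a continuous ergodic action of $\bbR$. The centre $Y_N$ of $\wt N$, with the action $\theta$, is the flow of weights.

Let $\kappa:N\to N'$ be a homomorphism of infinite factors with finite index, dimension $d(\kappa)$ and standard left inverse $\phi_\kappa$. Its canonical extension $\wt\kappa:\wt N\to\wt N'$ is defined by
$$\wt\kappa(x)=\kappa(x)\quad(x\in N),\qquad \wt\kappa(\varphi^{it})=d(\kappa)^{it}(\varphi\circ\phi_\kappa)^{it}.$$
It commutes with $\theta$ and respects composition, and $(\kappa,\kappa')=(\wt\kappa,\wt\kappa')^\theta$ (see \cite[\S2]{Iz} and \cite[Appendix]{MT2}).

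For an endomorphism $\rho$ of finite index put $H_\rho=(\id,\wt\rho)$. Following Izumi, $\rho$ is \emph{modular} if $H_\rho$ contains finitely many isometries $V_a$ with $\sum_aV_aV_a^\ast=1$. In that case $H_\rho$ is a free $Y_N$-module with basis $(V_a)$, and $\wt\rho$ is the identity on $Y_N$.

An irreducible $\rho$ with $H_\rho\neq0$ is modular \cite[\S3]{Iz}. We recall the reason, which applies in every type. The Hilbert $Y_N$-module $H_\rho$ has constant rank by ergodicity, so it has an orthonormal basis $(V_a)$. The projection $\sum_aV_aV_a^\ast$ lies in $(\wt\rho,\wt\rho)^\theta=\bbC$, and the basis is finite because the index is finite.

Fix $R\in(\id_N,\bar\kappa\kappa)$ and $\bar R\in(\id_{N'},\kappa\bar\kappa)$ with $\bar R^\ast\kappa(R)=1$ and $R^\ast\bar\kappa(\bar R)=1$.

\begin{Lemma} \label{lem:frob}
Let $\kappa,\kappa':N\to N'$ have finite index, with $\kappa$ irreducible.
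\begin{itemize}
\item[(a)] We have $(\wt\kappa,\wt\kappa')=\bar R^\ast\,\wt\kappa(H_{\bar\kappa\kappa'})$. This is non-zero if and only if $\bar\kappa\kappa'$ has an irreducible modular summand.
\item[(b)] If $\id$ is the only irreducible modular summand of $\bar\kappa\kappa$, then $(\wt\kappa,\wt\kappa)=\wt\kappa(Y_N)$.
\item[(c)] We have $(\wt\kappa,\wt\kappa)=Y_{N'}$ if and only if $\id$ is the only irreducible modular summand of $\kappa\bar\kappa$.
\item[(d)] We have $\wt N'=\wt\kappa(\wt N)\bar R$.
\end{itemize}
\end{Lemma}

\begin{proof}
The elements $R$, $\bar R$ also solve the conjugate equations for $\wt\kappa$ and $\wt{\bar\kappa}$. Hence we have the Frobenius bijections
$$H_{\bar\kappa\kappa'}\to(\wt\kappa,\wt\kappa'),\quad h\mapsto\bar R^\ast\wt\kappa(h),\qquad\qquad(\wt\kappa,\wt\kappa)\to H_{\kappa\bar\kappa},\quad a\mapsto a\bar R.$$
For any $\rho$ we have $H_\rho\cong\bigoplus_\tau(\tau,\rho)\otimes H_\tau$, where $\tau$ runs over the irreducible summands of $\rho$. The term $\tau=\id$ is $RY_N$ for $\rho=\bar\kappa\kappa$, and $\bar RY_{N'}$ for $\rho=\kappa\bar\kappa$. This gives (a)--(c). For (d), $x=\kappa(R^\ast)\bar Rx=\wt\kappa\big(R^\ast\wt{\bar\kappa}(x)\big)\bar R$.
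\end{proof}

\subsection{Removing the modular endomorphisms}

Fix an outer action of a complete multifusion category $\cF$ on factors $N_i$, and write $Y_i=Y_{N_i}$.

\begin{Def}
An outer action of a fusion category is {\bf reduced} if no simple object other than the unit acts by a modular endomorphism. An index $i$ is {\bf reduced} if the action of $\cF_{ii}$ on $N_i$ is reduced.
\end{Def}

\begin{Prop} \label{prop:reduced}
There is a reduced index.
\end{Prop}

\begin{proof}
Start with any index $i$. The modular endomorphisms in $\cF_{ii}$ are closed under composition, sums and summands, so they form a fusion subcategory $\cD$. On $\cD$, the assignment $\rho\mapsto H_\rho$ is a faithful tensor functor to free $Y_i$-modules, with tensor structure $h\otimes k\mapsto hk$. If $(V_a)$ and $(W_b)$ are bases of $H_\rho$ and $H_\sigma$, then
$$\varepsilon(\rho,\sigma)=\sum_{a,b}W_bV_aW_b^\ast V_a^\ast$$
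is the unique element with $\varepsilon(\rho,\sigma)hk=kh$ for all $h\in H_\rho$, $k\in H_\sigma$. By uniqueness it is fixed by $\theta$, so it lies in $(\rho\sigma,\sigma\rho)$. The functor $H$ takes it to the flip, so $\varepsilon$ is a symmetric braiding on $\cD$. Composing $H$ with any character of the $C^\ast$-algebra $Y_i$ gives a symmetric fibre functor. Hence $\cD\simeq\Rep(K)$ for a finite group $K$.

Let $Q\in\cD$ be the commutative algebra $\Fun(K)$. As $\cF$ is complete, we may write $Q=\bar\kappa\kappa$ with $\kappa\in\cF_{ji}$ simple, and with multiplication $\mu=\bar\kappa(\bar R^\ast)$. For simple $\tau\in\cD$ we have $\dim(\kappa\tau,\kappa)=\dim(\tau,Q)=d(\tau)$. Therefore
\begin{equation} \label{eqn:absorb}
\kappa\tau\cong\kappa^{\oplus d(\tau)}.
\end{equation}
We will show that $j$ is reduced.

Let $S=(\wt\kappa,\wt\kappa)$, the relative commutant of $\wt\kappa(\wt N_i)$ in $\wt N_j$. By Lemma \ref{lem:frob}(a) its elements are $s(h)=\bar R^\ast\wt\kappa(h)$, for $h\in H_Q$. Using $\bar R\bar R=\kappa\bar\kappa(\bar R)\bar R$, we find
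$$s(h)s(k)=\bar R^\ast\bar R^\ast\,\wt\kappa\big(\wt Q(h)k\big)=s(\mu kh).$$
Since $\mu\,\varepsilon(Q,Q)=\mu$, the algebra $S$ is commutative. For a basis $(V_a)$ of $H_Q$ we have $\bar R=\sum_a\wt\kappa(V_a)s(V_a)^\ast$. So by Lemma \ref{lem:frob}(d), $\wt N_j$ is generated by $\wt\kappa(\wt N_i)$ and $S$. It follows that $S$ is central, and
\begin{equation} \label{eqn:generate}
\wt N_j=\wt\kappa(\wt N_i)\vee Y_j.
\end{equation}

Now let $\sigma\in\cF_{jj}$ be simple and modular. Then $0\neq H_\sigma\subset(\wt\kappa,\wt\sigma\wt\kappa)$. By Lemma \ref{lem:frob}(a), $\bar\kappa\sigma\kappa$ contains a simple $\tau\in\cD$, so $(\kappa\tau,\sigma\kappa)\neq0$. By \eqref{eqn:absorb} there is a non-zero $a\in(\kappa,\sigma\kappa)$. The relation $ax=\wt\sigma(x)a$ holds for $x\in\wt\kappa(\wt N_i)$. It also holds for $x\in Y_j$, because $\wt\sigma$ is the identity on $Y_j$. By \eqref{eqn:generate} it holds for all $x$. Thus $a\in(\id,\sigma)$, and $\sigma\cong\id$.
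\end{proof}

\subsection{The invariant of an outer action}

\begin{Def}
A {\bf flow datum} for $\cF$ is a triple $(\Gamma,E,Y)$. Here $\Gamma$ is a finite group, $E:\Rep(\Gamma)\to\cZ(\cF)$ is a fully faithful braided functor, and $Y$ is an ergodic flow with a faithful action of $\Gamma$ commuting with $\bbR$. Two flow data are isomorphic if there is an identification of the groups under which the functors are monoidally isomorphic and the flows are equivariantly isomorphic.
\end{Def}

Let $i$, $j$ be reduced and $\kappa\in\cF_{ji}$ simple. By Lemma \ref{lem:frob}(b) and (c), $\wt\kappa$ restricts to an isomorphism of flows
$$\md(\kappa):Y_i\to Y_j,$$
its Connes--Takesaki module. If $\kappa'\in\cF_{kj}$ is simple, $k$ is reduced and $w\in(\kappa'',\kappa'\kappa)$ is an isometry, then $\wt\kappa''(y)=w^\ast\wt\kappa'\wt\kappa(y)w=\wt\kappa'\wt\kappa(y)$ for $y\in Y_i$. Thus
\begin{equation} \label{eqn:mod}
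\md(\kappa'')=\md(\kappa')\md(\kappa)\qquad\text{for all simple }\kappa''\prec\kappa'\kappa.
\end{equation}

In particular, the modules of the simple objects of $\cF_{ii}$ form a finite group $\Gamma_i$ of automorphisms of the flow $Y_i$, and $\md$ is a faithful $\Gamma_i$-grading of $\cF_{ii}$. Such a grading defines a fully faithful braided functor
$$E_i:\Rep(\Gamma_i)\to\cZ(\cF_{ii})\simeq\cZ(\cF).$$
It sends $V$ to the object $V\otimes1_i$, whose half-braiding with an object $X$ of degree $g$ is $g\otimes1_X$.

\begin{Prop} \label{prop:invariant}
The isomorphism class $(\Gamma,E,Y)$ of the flow datum $(\Gamma_i,E_i,Y_i)$ does not depend on the reduced index $i$. An index $j$ is reduced if and only if, for every $V$, the component of $E(V)$ in $\cF_{jj}$ is a multiple of $1_j$.
\end{Prop}

\begin{proof}
Let $i$ be reduced, let $j\neq i$, and choose a simple $\kappa\in\cF_{ji}$.

Suppose that $j$ is reduced, and identify $Y_j$ with $Y_i$ by $\md(\kappa)$. By \eqref{eqn:mod} we then have $\Gamma_j=\Gamma_i$, and $\md$ is a $\Gamma_i$-grading of the whole corner on $\{i,j\}$. This grading defines a functor from $\Rep(\Gamma_i)$ to the centre of that corner, whose two restrictions are $E_i$ and $E_j$. This proves the first assertion and one direction of the second.

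Conversely, let $V$ be a faithful representation, and suppose that the component of $E(V)$ in $\cF_{jj}$ is $V'\otimes1_j$ for a vector space $V'$. Since $\kappa$ and $\bar\kappa$ are simple, the half-braidings with them are $u\otimes1_\kappa$ and $u'\otimes1_{\bar\kappa}$, for linear maps $u:V\to V'$ and $u':V'\to V$. The half-braiding with $\bar\kappa\kappa$ is therefore $u'u\otimes1_{\bar\kappa\kappa}$. So all simple summands of $\bar\kappa\kappa$ have the same degree as the summand $1_i$, and $\wt{\bar\kappa}\wt\kappa$ is the identity on $Y_i$.

For $y\in Y_i$ it follows that $\bar R\,\wt\kappa(y)=\wt\kappa\wt{\bar\kappa}\wt\kappa(y)\bar R=\wt\kappa(y)\bar R$. By Lemma \ref{lem:frob}(d), $\wt\kappa(y)$ is central. By (b) we get $(\wt\kappa,\wt\kappa)=Y_j$, so by (c) the only irreducible modular summand of $\kappa\bar\kappa$ is $\id$.

Let $\sigma\in\cF_{jj}$ be simple and modular. As in the previous proof, $\bar\kappa\sigma\kappa$ has an irreducible modular summand. This must be $\id$, since $i$ is reduced. Hence $\sigma\prec\kappa\bar\kappa$, and so $\sigma\cong\id$.
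\end{proof}

If $\cF$ is not complete, we define the flow datum of an outer action by first extending it to a complete category, using Lemma \ref{lem:corner}. Any two completions are corners of a third, so the choice does not matter. The flow datum depends only on the equivalence class of the action, and is natural for equivalences of $\cF$.

\section{Classification of injective module categories} \label{sect:classification}

\subsection{Reduced actions on injective factors}

In this subsection $N$ is an infinite injective factor not of type I. For a free ultrafilter $\omega$, let $N^\omega$ be the Ocneanu ultrapower. Let $N_\omega\subset N^\omega$ be the algebra of bounded sequences $(x^k)$ with $\lim_\omega\|x^k\varphi-\varphi x^k\|=0$ for all $\varphi\in N_\ast$. It commutes with $N$, and has the faithful normal trace $\tau_\omega(x)=\lim_\omega\varphi(x^k)$, where $\varphi$ is any normal state. Endomorphisms $\rho$, $\sigma$ of finite index are \emph{approximately unitarily equivalent} if there are unitaries $u^k\in N$ with
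$$\|u^k(\varphi\circ\phi_\rho)-(\varphi\circ\phi_\sigma)u^k\|\to0\qquad(\varphi\in N_\ast).$$
We quote four results.

\begin{itemize}
\item[(A1)] The map $N\mapsto Y_N$ is a bijection from isomorphism classes of such factors to isomorphism classes of ergodic flows \cite{Co,Kr,Ha}. There is a homomorphism $g\mapsto\gamma_g$ from the automorphism group of the flow $Y_N$ to $\Aut(N)$, with $\md(\gamma_g)=g$ \cite{ST2}. In type $\mathrm{II}_\infty$ this is a trace-scaling flow.

\item[(A2)] Every unitary fusion category has an outer action on the injective $\mathrm{II}_\infty$ factor $\mathcal{R}$ \cite{HY}.

\item[(A3)] Let $\rho$ be an endomorphism of $N$ of finite index. If $\rho$ acts as the identity on $N_\omega$, then it is modular. If $\wt\rho$ is the identity on $Y_N$, then $\rho$ is approximately inner of rank $d=d(\rho)$. In particular, there are then partial isometries $v^k_a\in N$, $1\leq a\leq n=\lfloor d\rfloor+1$, with
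\begin{equation} \label{eqn:rank}
\sum_av^k_av^{k\ast}_a=1,\qquad\lim_k\|d^{-1}v^k_a\varphi-(\varphi\circ\phi_\rho)v^k_a\|=0\quad(\varphi\in N_\ast).
\end{equation}
These are contained in the two main theorems of \cite{MT1}.

\item[(A4)] Call an action $\alpha$ of a unitary fusion category on $N$ \emph{centrally free} if, for each simple $X\not\cong1$, there is no non-zero $a\in N$ with $\alpha_X(x)a=ax$ for all $x\in N_\omega$. Let $\alpha$, $\beta$ be centrally free outer actions such that $\alpha_X$ and $\beta_X$ are approximately unitarily equivalent for each simple $X$. Then $\alpha$ and $\beta$ are cocycle conjugate. This is the main theorem of \cite{To}, which holds for all amenable categories.
\end{itemize}

The algebra $N_\omega$ need not be a factor, so we give the details of the passage from (A3) to (A4).

\begin{Lemma} \label{lem:aue}
If $d(\rho)=d(\sigma)$, and $\wt\rho$, $\wt\sigma$ are the identity on $Y_N$, then $\rho$ and $\sigma$ are approximately unitarily equivalent.
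\end{Lemma}

\begin{proof}
Choose $v^k_a$ for $\rho$ and $w^k_a$ for $\sigma$ as in \eqref{eqn:rank}. Since $\varphi\circ\phi_\rho$ is faithful when $\varphi$ is, \eqref{eqn:rank} shows that multiplication by these sequences preserves bounded $\ast$-strongly null sequences. They therefore define elements $v_a,w_a\in N^\omega$. Evaluating \eqref{eqn:rank} at $v_a^{k\ast}$ and summing over $a$ shows that $\sum_av^{k\ast}_av^k_a\to d$ weakly.

Let $\nu(k)\geq k$. By \eqref{eqn:rank} and its adjoint, the sequences $v_a^{k\ast}v_b^{\nu(k)}$ lie in $N_\omega$. They form a partial isometry in $M_n(N_\omega)$ between the projections
$$P=\mathrm{diag}(v^{k\ast}_av^k_a),\qquad P_\nu=\mathrm{diag}(v^{\nu(k)\ast}_av^{\nu(k)}_a).$$
Let $z=(z^k)$ be in the centre of $N_\omega$, and let $\varphi$ be a normal state. Choose $\nu(k)$ so large that
$$\Big|\varphi\Big(z^k\sum_av^{\nu(k)\ast}_av^{\nu(k)}_a\Big)-d\,\varphi(z^k)\Big|<1/k.$$
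Then $(\Tr\otimes\tau_\omega)(zP)=(\Tr\otimes\tau_\omega)(zP_\nu)=d\,\tau_\omega(z)$. The same holds for $P'=\mathrm{diag}(w_a^\ast w_a)$. So $P$ and $P'$ have the same centre-valued trace, and there is a partial isometry $(y_{ab})\in M_n(N_\omega)$ from $P$ to $P'$.

The element $u=\sum_{a,b}w_ay_{ab}v_b^\ast$ is a unitary of $N^\omega$, so it is represented by unitaries $u^k$. By \eqref{eqn:rank}, $\lim_\omega\|u^k(\varphi\circ\phi_\rho)-(\varphi\circ\phi_\sigma)u^k\|=0$ for all $\varphi$. As $N_\ast$ is separable, a subsequence has the required property.
\end{proof}

\begin{Prop} \label{prop:unique}
Let $\alpha$, $\beta$ be reduced outer actions of a unitary fusion category on $N$, with $\md(\alpha_X)=\md(\beta_X)$ for all simple $X$. Then they are cocycle conjugate.
\end{Prop}

\begin{proof}
Let $X\not\cong1$ be simple. The elements $a\in N$ with $\alpha_X(x)a=ax$ for all $x\in N_\omega$ form a weakly closed right ideal $pN$. This ideal is stable under left multiplication by $\alpha_X(N)$, so $p\in(\alpha_X,\alpha_X)=\bbC$. If $p=1$, then $\alpha_X$ is modular by (A3). Hence $p=0$, and $\alpha$ is centrally free. So is $\beta$.

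Put $g=\md(\alpha_X)$. Lemma \ref{lem:aue} applies to $\alpha_X\gamma_g^{-1}$ and $\beta_X\gamma_g^{-1}$. The same unitaries show that $\alpha_X$ and $\beta_X$ are approximately unitarily equivalent. Now apply (A4).
\end{proof}

\subsection{Classification for unitary fusion categories}

\begin{Thm} \label{thm:outer}
Let $\cF$ be a multifusion category. The flow datum gives a bijection from equivalence classes of injective outer actions of $\cF$ not of type I to isomorphism classes of flow data for $\cF$.
\end{Thm}

\begin{proof}
By Lemma \ref{lem:corner} we may assume that $\cF$ is complete.

Let $\alpha$, $\beta$ have isomorphic flow data. By Proposition \ref{prop:invariant} they have the same reduced indices, and by Proposition \ref{prop:reduced} there is one, say $i$. Compute both flow data at $i$. After identifying the groups, we have two $\Gamma$-gradings $\deg_\alpha$, $\deg_\beta$ of $\cF_{ii}$ which define monoidally isomorphic functors $E$. We also have an equivariant isomorphism of flows $f:Y_i^\alpha\to Y_i^\beta$.

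On underlying objects, the isomorphism of functors is a monoidal automorphism of the forgetful functor of $\Rep(\Gamma)$. It is therefore given by an element $g\in\Gamma$. Compatibility with the half-braidings says that $\deg_\beta=g\deg_\alpha g^{-1}$. Thus $gf$ intertwines $\md(\alpha_X)$ and $\md(\beta_X)$ for every simple $X\in\cF_{ii}$. By (A1), $gf$ is induced by an isomorphism $N_i^\alpha\to N_i^\beta$. By Proposition \ref{prop:unique} the two actions of $\cF_{ii}$ are equivalent, and by Lemma \ref{lem:corner} so are $\alpha$ and $\beta$.

We now realise a given flow datum $(\Gamma,E,Y)$. Put $A=E(\Fun(\Gamma))$. By Proposition \ref{prop:dominant}, applied to a fusion corner, $\cZ(\cF)^0_A$ is a Drinfeld centre. So by (E1), $A$ is contained in a Lagrangian algebra $L$. As $\cF$ is complete, there is an index $i$ for which $\cZ(\cF)\to\cF_{ii}$ is the free $L$-module functor. Since $E(V)\otimes A\cong A^{\oplus\dim V}$ as $A$-modules, this functor sends $E(V)$ to a multiple of $1_i$.

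We obtain a symmetric fibre functor on $\Rep(\Gamma)$, which we may identify with the forgetful functor. The half-braiding with a simple $X\in\cF_{ii}$ is a monoidal automorphism of it, that is, an element $\deg X\in\Gamma$. This is a grading of $\cF_{ii}$ which defines $E$. It is faithful because $E$ is full.

Let $\alpha^0$ be an outer action of $\cF_{ii}$ on $\mathcal R$, and let $\Tr$ be the trace of $\mathcal R$. For simple $X$, irreducibility gives $d(X)\Tr\circ\,\phi_{\alpha^0_X}=c_X\Tr$ with $c_X>0$. The canonical extension multiplies the central element $\Tr^{it}$ by $c_X^{it}$. As in \eqref{eqn:mod}, the $c_X$ form a finite subgroup of $\bbR_{>0}$, so they all equal $1$.

Let $N$ be the factor with flow $Y$ given by (A1). For homogeneous $X$ define
\begin{equation} \label{eqn:model}
\alpha_X=\alpha^0_X\otimes\gamma_{\deg X}\qquad\text{on }\ \mathcal R\,\overline\otimes\,N.
\end{equation}
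With the tensor structure of $\alpha^0$, this is an outer action. Using the weights $\Tr\otimes\varphi$, we identify the core with $\mathcal R\,\overline\otimes\,\wt N$. Since $c_X=1$, we have $\wt\alpha_X=\alpha^0_X\otimes\wt\gamma_{\deg X}$. The slices of an element of $H_{\alpha_X}$ lie in $(\id,\alpha^0_X)$, so $\alpha$ is reduced. Also $\md(\alpha_X)=\deg X$. The extension of $\alpha$ to $\cF$ therefore has flow datum $(\Gamma,E,Y)$.
\end{proof}

Consider triples $(A,\Gamma,Y)$, where $A$ is an \'etale algebra in $\cZ(\cC)$, $\Gamma$ is a subgroup of $\Aut(A)$, and $Y$ is an ergodic flow with a faithful commuting action of $\Gamma$. An isomorphism of triples is an algebra isomorphism carrying one subgroup onto the other, together with an equivariant isomorphism of flows.

\begin{Thm} \label{thm:general}
Let $\cC$ be a unitary fusion category. Up to equivalence, its indecomposable injective $W^\ast$-module categories are as follows.
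\begin{itemize}
\item Those of type I are the completions, under countable direct sums, of the indecomposable semisimple module categories. They correspond bijectively to isomorphism classes of Lagrangian algebras in $\cZ(\cC)$.
\item The others correspond bijectively to isomorphism classes of triples $(A,\Gamma,Y)$.
\end{itemize}
Let $\cM_A$ denote the type II module category with triple $(A,1,Y_{\mathcal R})$. Then the triple $(A,1,Y_N)$ belongs to $\cM_A\boxtimes\Mod(N)$.
\end{Thm}

\begin{proof}
By Proposition \ref{prop:outer} we must classify the outer actions of the categories $\cC_B$. A type I factor has only one irreducible bimodule. So $\cC_B$ has an outer action of type I exactly when its fusion corners are trivial, that is, when $B$ is Lagrangian. That action is unique by Lemma \ref{lem:corner}, and $\cC_B$ is the category of endofunctors of the semisimple module category belonging to $B$.

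By Theorem \ref{thm:outer}, the remaining module categories are classified by $B$ together with a flow datum $(\Gamma,E,Y)$, where $E$ takes values in $\cZ(\cC_B)\simeq\cZ(\cC)^0_B$. By (E3), to give $(B,\Gamma,E)$ is to give $(A,\Gamma)$, and isomorphisms correspond. The last assertion is \eqref{eqn:model} with $\Gamma=1$.
\end{proof}

\begin{Rem}
The translation flow and the one-point flow have no non-trivial automorphisms of finite order. So there is one module category of type II, and one of type $\mathrm{III}_1$, for each \'etale algebra. If $Y$ is periodic with a given period, then $\Gamma$ is cyclic, and its action is determined by the generator which acts as the smallest positive rotation. In that case the module categories correspond to pairs consisting of an \'etale algebra $A$ and a conjugacy class in $\Aut(A)$.
\end{Rem}

\subsection{Classification of module categories for $SO(3)_{2m}$}

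We can now state the main result for $SO(3)$.

\begin{Thm} \label{thm:main}
Up to equivalence, the indecomposable injective $W^\ast$-module categories over $\cC^m$ are the following.
\begin{itemize}
\item There are six of type I for $m=4$ and $m=7$, and two for all other $m$. They are the completions of the indecomposable semisimple module categories, each of which has a unique $\ast$-structure.
\item For $m\geq2$ the others are the pairwise inequivalent module categories
$$\cM_A\boxtimes\Mod(N).$$
Here $N$ is any infinite injective factor not of type I, and $A$ is one of the $e(m)$ algebras of Proposition \ref{prop:count}. Thus for each $N$ there are seven for $m=2$ and $m=4$, fifteen for $m=7$, and three otherwise.
\item For $m=1$ there are three of this form for each $N$. There are two more for each isomorphism class of ergodic flows equipped with an automorphism of order three.
\end{itemize}
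Moreover, let $m\neq2,7$, and drop the assumption of injectivity. Then every indecomposable $W^\ast$-module category is either an outer action of $\cC^m$ on a factor, or is $\cM\boxtimes\Mod(N)$ with $\cM$ of type I and $N$ a factor.
\end{Thm}

\begin{proof}
The list follows from Theorem \ref{thm:general}, Proposition \ref{prop:count} and (E2). For $m\neq2,7$, the algebra $B$ of Proposition \ref{prop:outer} is either trivial or Lagrangian. In the first case $\cC_B=\cC^m$. In the second case the fusion corners of $\cC_B$ are trivial, and Lemma \ref{lem:corner} shows that its outer actions are the categories $\cM\boxtimes\Mod(N)$.
\end{proof}

\begin{Rem} \label{rem:14}
For $m=7$, twisting a module category by $\iota$ applies $\iota\boxtimes\iota$ to its Lagrangian algebra. By Lemma \ref{lem:twins}, this fixes none of the four Lagrangian algebras built from $F_\pm$. Twisting does not change the graph of $\rho_1$. Hence each of the graphs $\mathcal E_{14}$ and $\mathcal E_{14}^c$ of \cite{EP} carries two inequivalent $\ast$-module categories. They are identified in \cite[\S4]{EP} on the ground that $Q_+$ and $Q_-$ act by the same matrix, but equality of these matrices does not give an equivalence of module categories.

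As a check, the centre of the even part of $E_8$ is the product of $\cC^7$ and a reversed Fibonacci category \cite{EM1}. Its Lagrangian algebras correspond to the non-trivial \'etale algebras of $\cC^7$. There must be at least two, since the even and odd vertices of $E_8$ give inequivalent module categories.
\end{Rem}

\begin{Rem}
Injectivity cannot be dropped from the list. There are $\mathrm{II}_1$ factors whose only irreducible finite index bimodule is the trivial one \cite{Va}. Over such a factor $B$ must be Lagrangian, so there are only $\ell(m)$ module categories instead of $e(m)$.
\end{Rem}

\section{Subfactors of finite depth} \label{sect:subfactors}

The standard invariant of a subfactor of finite index and finite depth is a multifusion category $\cF$ with two indices, together with a generating object $\kappa\in\cF_{21}$. We say that an inclusion of infinite injective factors \emph{splits} if it is the tensor product of a type II inclusion with a factor.

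\begin{Thm}
Inclusions of infinite injective factors not of type I with standard invariant $(\cF,\kappa)$ are classified by flow data for $\cF$, up to isomorphism and up to autoequivalences of $\cF$ which fix the isomorphism class of $\kappa$. An inclusion splits if and only if $\Gamma=1$. All of them split if and only if $\cZ(\cF)$ has no non-trivial Tannakian subcategory.
\end{Thm}

\begin{proof}
An inclusion, with an identification of its standard invariant with $(\cF,\kappa)$, is the same as an outer action of $\cF$, the inclusion being $\kappa(N_1)\subset N_2$. So the first assertion is Theorem \ref{thm:outer}. The second follows from \eqref{eqn:model}. For the third, every finite group $\Gamma$ acts faithfully on some ergodic flow. For example, take the Bernoulli action of $\bbZ\times\Gamma$ and suspend the action of $\bbZ$.
\end{proof}

For $m\geq2$, Proposition \ref{prop:count} and (E3) show that $\cZ(\cC^m)$ has no non-trivial Tannakian subcategory. So every such inclusion whose even part is Morita equivalent to $\cC^m$ splits, and is determined by its standard invariant and its ambient factor. This applies in particular to the $\mathcal A_{2m}$ standard invariant considered in \cite[\S6.3]{EP}.

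\end{document}
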